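\documentclass[11pt,leqno]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\title{Sharp Gaussian Concentration of Norms and Convex Sets\\ without a Distinguished Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fluctuations of a norm of a standard Gaussian vector in $\R^n$ when no single direction matters. For every convex body in $\ell$-position, a deviation of relative size $\varepsilon$ has probability at most $Cn^{-c\max\{\varepsilon,\varepsilon^2\}}$, and the cube attains this rate. In this position the bound was known for bodies with a $1$-unconditional basis. For general symmetric bodies it was known only in a position constructed for the purpose. As a consequence, random sections of dimension $c\varepsilon\log n/\log(1/\varepsilon)$ are $(1+\varepsilon)$-Euclidean, even if the body is not symmetric. The same method gives the Kahn--Kalai--Linial theorem for convex influences with the optimal logarithm, in place of its square root. It also gives a junta theorem whose exponent is linear in the total influence, as conjectured by De, Nadimpalli, and Servedio, though with a weaker dependence on the accuracy than they proposed. The main tool is a dimension-free logarithmic Sobolev inequality for von Neumann entropy, in which the Jacobian is measured in nuclear norm.
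\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The maximum norm of a Gaussian vector fluctuates much less than the Gaussian concentration inequality predicts. The usual explanation is Talagrand's $L^1$--$L^2$ inequality, which needs a basis in which the gradient is sparse. A general norm has no such basis. In this paper we show that none is needed: it is enough that the gradient be small, on average, in every fixed direction.

Let $G\sim N(0,I_n)$ have law $\gamma$. A function under an expectation is evaluated at $G$ unless stated otherwise. Our assumptions and notation are
\begin{equation}\label{eq:setup}
\begin{gathered}
f:\R^n\to[0,\infty)\ \text{is convex},\qquad f(tx)=tf(x)\quad(t\ge0),\qquad M:=\E f>0,\\
\Lambda:=\E[\nabla f\,\nabla f^\top],\qquad L:=\log\bigl(M^2/\|\Lambda\|_{\op}\bigr).
\end{gathered}
\end{equation}
Every nonzero seminorm satisfies these assumptions. The parameter $L$ is large when the gradient is spread over many directions. The letters $c,C$ denote positive absolute constants.

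\begin{theorem}[Delocalized gradients]\label{thm:conc}
Under \eqref{eq:setup}, if $L\ge1$, then for every $\varepsilon>0$,
\begin{equation}\label{eq:conc}
\Pp(|f(G)-M|>\varepsilon M)\le C\exp\bigl(-c\max\{\varepsilon,\varepsilon^2\}L\bigr).
\end{equation}
In particular, $\Var f(G)\le CM^2/L^2$.
\end{theorem}

The hypothesis bounds the Lipschitz constant of $f$ by $CM/\sqrt L$, so Gaussian concentration gives the exponent $\varepsilon^2L$. The content of the theorem is the exponent $\varepsilon L$ for small $\varepsilon$. Section~\ref{sec:one} gives the proof.

Let $K$ be a compact convex set with the origin in its interior, and let $f(x):=\inf\{t>0:x\in tK\}$ be its gauge. We say that $K$ is in \emph{$\ell$-position} if $\E f(G)^2\le\E f(TG)^2$ whenever $\det T=1$. Every such $K$ has a linear image in this position.

\begin{corollary}[Bodies in $\ell$-position]\label{cor:ell}
Let $n\ge2$, and let $K$ be in $\ell$-position, with gauge $f$.

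\noindent\textup{(i)} We have $L\ge\log(n/8)$, and for every $\varepsilon>0$,
\[
\Pp(|f(G)-M|>\varepsilon M)\le Cn^{-c\max\{\varepsilon,\varepsilon^2\}}.
\]
\textup{(ii)} Let $0<\varepsilon<1/2$ and $1\le k\le c\varepsilon\log n/\log(1/\varepsilon)$. With probability at least $1-Cn^{-c\varepsilon}$, a uniformly random $k$-dimensional subspace $H$ satisfies
\[
\max_{x\in H,\ |x|=1}f(x)\le(1+\varepsilon)\min_{x\in H,\ |x|=1}f(x).
\]
\end{corollary}

Tikhomirov~\cite{T18} obtained this result for bodies with a $1$-unconditional basis. To our knowledge, whether that assumption could be removed had remained open. The corollary removes it together with central symmetry. Both parts are sharp for the cube (Section~\ref{sec:sharp}). Appendix~\ref{app:cor} contains the proof.

\subsection{Convex influences}

We next pass from functions to sets. Let $K=-K$ be closed and convex, with $p:=\gamma(K)\in(0,1)$. Following De, Nadimpalli, and Servedio~\cite{DNS}, but omitting their factor $1/\sqrt2$, define
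\begin{equation}\label{eq:inf}
A_K:=\E[\ind_K(G)(I_n-GG^\top)],\qquad \Inf_v(K):=v^\top A_Kv,\qquad \cI:=\tr A_K,
\end{equation}
where $|v|=1$. The matrix $A_K$ is positive semidefinite. The \emph{total influence} $\cI$ equals the derivative of $s\mapsto\gamma(sK)$ at $s=1$.

\begin{theorem}[KKL theorem for convex sets]\label{thm:kkl}
Let $V_K:=p(1-p)$ and $\delta_K:=\max_{|v|=1}\Inf_v(K)$. Then
\[
\cI\ge c\,V_K\log(V_K/\delta_K).
\]
\end{theorem}

The bound in~\cite{DNS} has the square root of this logarithm. If the orthogonal symmetries of $K$ act irreducibly, then $\delta_K=\cI/n$, and the theorem gives $\cI\ge cV_K\log n$. These are the orders in the Boolean theorem of Kahn, Kalai, and Linial~\cite{KKL}.

A \emph{cylinder over} a subspace is a set whose indicator depends only on the orthogonal projection onto that subspace. It was conjectured in~\cite{DNS} that a direction of small influence is nearly irrelevant, uniformly in $n$. One of our lemmas gives a short proof of this.

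\begin{proposition}[A direction of small influence]\label{prop:one}
If $\Inf_v(K)\le\delta\le c$, there is a symmetric convex cylinder $K'$ over $v^\perp$, possibly empty, such that
\[
\gamma(K\triangle K')\le C\{\log\log(1/\delta)\}^{3/2}/\sqrt{\log(1/\delta)}.
\]
\end{proposition}

\subsection{Approximation by juntas}

When some directions are important, we condition on them. Given a subspace $\cE$, let $G'$ have the same projection on $\cE$ as $G$ and an independent standard Gaussian component in $\cE^\perp$.

\begin{theorem}[Junta theorem for gauges]\label{thm:junta}
Let $f,M,\Lambda$ be as in \eqref{eq:setup}, and let $\lambda\ge1$. Let $\cE$ be spanned by the eigenvectors of $\Lambda$ with eigenvalues above $e^{-\lambda}M^2$. Then $\dim\cE\le2\pi e^\lambda$, and
\[
\Pp(|f(G)-f(G')|>sM)\le\frac C{s\lambda}\qquad(s>0).
\]
\end{theorem}

Thus, with probability $0.99$, a norm is determined to relative accuracy $s\le1$ by $e^{C/s}$ linear functionals. This order is optimal.

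\begin{corollary}[Junta theorem for convex sets]\label{cor:junta}
Let $K$ be as in \eqref{eq:inf}, and let $0<\varepsilon<1$. There is a symmetric convex cylinder $K'$, possibly empty, over a subspace of dimension at most
\[
\exp\bigl\{C\cI/(p\varepsilon^2)\bigr\}
\]
such that $\gamma(K\triangle K')\le\varepsilon$. The dimension may also be taken at most $\exp(C\cI/\varepsilon^3)$.
\end{corollary}

The analogue of Friedgut's theorem~\cite{Fr} conjectured in~\cite{DNS} has dimension $\exp(C\cI/\varepsilon)$. The corollary proves it for each fixed $\varepsilon$, with the optimal dependence on $\cI$. We do not obtain the conjectured power of $\varepsilon$.

\subsection{Relationship to the Literature}

Milman~\cite{Mil} derived Dvoretzky's theorem from concentration of measure. Gordon~\cite{Gor} obtained sections of dimension $c\varepsilon^2\log n$, and Schechtman~\cite{Sch} improved the factor $\varepsilon^2$ to $\varepsilon/\log^2(1/\varepsilon)$ for normed spaces. Tikhomirov~\cite{T18} connected the random version of the problem with superconcentration~\cite{Cha}. He treated unconditional bodies in $\ell$-position and showed that John's position is worse. Paouris and Valettas~\cite{PV} then proved that every normed space has \emph{some} position with the concentration in Corollary~\ref{cor:ell}(i). They construct it from a subspace with an approximately unconditional basis, supplied by the Alon--Milman theorem. Both works use Talagrand's inequality~\cite{Tal,CL} in coordinates.

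Dimension-free junta theorems for norms were proved by De, Nadimpalli, O'Donnell, and Servedio~\cite{DNOS}. Sudakov's minoration and the Poincar\'e inequality give dimension $e^{C/s^2}$ in the setting of Theorem~\ref{thm:junta}. Table~\ref{tab} summarizes the comparisons.

\begin{table}[htb]
\centering\small
\caption{Earlier bounds and the present results, with constants suppressed.}\label{tab}
\smallskip
\begin{tabularx}{\textwidth}{@{}lXX@{}}
\toprule
Problem & Earlier result & This paper\\
\midrule
Tail bound $n^{-c\varepsilon}$ & Unconditional bodies in $\ell$-position~\cite{T18}; symmetric bodies in a constructed position~\cite{PV} & All convex bodies in $\ell$-position\\[2pt]
Lower bound on $\cI/V_K$ & $\sqrt{\log(V_K/\delta_K)}$ \ \cite{DNS} & $\log(V_K/\delta_K)$\\[2pt]
Junta dimension for norms & $e^{C/s^2}$, by covering & $e^{C/s}$\\
\bottomrule
\end{tabularx}
\end{table}

Our starting point is an idea from the proof by Chernozhukov, Chetverikov, Kato, and Koike~\cite{CCKK} of a central limit theorem over rectangles. They avoid rank factors by measuring matrices of second derivatives in \emph{nuclear norm} and pairing them with matrices bounded in operator norm. Log-concavity gives the matrix a sign, apart from a rank-one term, so its nuclear norm reduces to a trace. The trace is then estimated in a way that retains the Gaussian width and the probability of a boundary layer. See their Lemmas~1, B.2, and~B.4, and the related estimate for convex cells in~\cite[Lemma~12]{GZ}.

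We use this mechanism to bound Hessians in Lemma~\ref{lem:layer} and in Section~\ref{sec:two}. The new step is Proposition~\ref{prop:lsi}, which converts a nuclear-norm bound into a bound on the number of directions that a gradient can occupy. Its proof follows the semigroup approach to Gross's inequality~\cite{Gro}, applied to matrix entropy as in~\cite{CT}, and uses the classical Fourier representation of Schur multipliers~\cite{Bha}. On the discrete cube, influence inequalities were derived from logarithmic Sobolev inequalities in~\cite{FS}.

\section*{Plan of the Paper}

Section~\ref{sec:one} states the entropy inequality, deduces a variance inequality, and proves Theorem~\ref{thm:conc}. Section~\ref{sec:two} proves Theorems~\ref{thm:kkl} and~\ref{thm:junta}. Section~\ref{sec:sharp} shows sharpness, and Section~\ref{sec:open} describes what remains open. Appendix~\ref{app:lsi} proves the entropy inequality. Appendix~\ref{app:cor} proves the corollaries and Proposition~\ref{prop:one}.

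\section{Proof of Theorem~\ref{thm:conc}}\label{sec:one}

We write $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm and $\|\cdot\|_*$ for the nuclear norm, the sum of the singular values. The class $C_b^k$ consists of bounded functions with bounded continuous derivatives through order $k$. The Ornstein--Uhlenbeck semigroup and its generator are
\[
P_th(x):=\E h(e^{-t}x+\sigma_tG),\qquad \sigma_t:=\sqrt{1-e^{-2t}},\qquad \cL:=\Delta-x\cdot\nabla.
\]
We will use the identity $\int_0^\infty e^{-2t}\sigma_t^{-1}\,dt=1$.

\subsection{An entropy inequality for vector fields}

\begin{proposition}[Logarithmic Sobolev inequality with a nuclear norm]\label{prop:lsi}
Let $\Phi\in C_b^1(\R^n;\R^m)$ have Jacobian $D\Phi$, and let $R:=\E[\Phi\Phi^\top]$. Then
\begin{equation}\label{eq:lsi}
\E\bigl[|\Phi|^2\log|\Phi|^2\bigr]-\tr(R\log R)\le4\,\E\|D\Phi\|_{\HS}^2+4\,\E\bigl[|\Phi|\,\|D\Phi\|_*\bigr].
\end{equation}
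\end{proposition}

For $m=1$, the left side is the usual entropy of $\Phi^2$. If $|\Phi|=1$, it is the von Neumann entropy of $R$. The nuclear term cannot be omitted: for bounded approximations of $\Phi(x)=x/\sqrt n$, the left side is about $\log n$, while $\E\|D\Phi\|_{\HS}^2$ is about $1$. Appendix~\ref{app:lsi} proves the proposition.

\subsection{From entropy to variance}

Applying \eqref{eq:lsi} to smoothed gradients gives a substitute for Talagrand's inequality that involves no basis.

\begin{proposition}[Variance inequality]\label{prop:var}
Let $\R^n=\cE\oplus\cF$ be an orthogonal decomposition, and let $h\in C_b^2(\R^n)$ satisfy $|h|\le B$. Suppose that $\delta>0$ and $\E(\partial_vh)^2\le\delta$ for every unit vector $v\in\cF$. Let $V$ be the expected conditional variance of $h(G)$ given the projection of $G$ on $\cE$. Then
\begin{equation}\label{eq:var}
V\log(V/\delta)\le4\,\E|\nabla h|^2+8B\,\E\|\nabla^2h\|_*.
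\end{equation}
\end{proposition}

\begin{proof}
Let $P_t^\cF$ and $\nabla_\cF$ act only on the variable in $\cF$, and define
\[
\Phi_t:=\nabla_\cF P_t^\cF h=e^{-t}P_t^\cF\nabla_\cF h,\qquad m_t:=\E|\Phi_t|^2.
\]
The semigroup formula for the variance gives $V=2\int_0^\infty m_t\,dt$.

We first bound the left side of \eqref{eq:lsi} for $\Phi_t$. The matrix $\E[\Phi_t\Phi_t^\top]$ has trace $m_t$ and operator norm at most $e^{-2t}\delta$. Also $\E[|\Phi_t|^2\log|\Phi_t|^2]\ge m_t\log m_t$. The left side is therefore at least $m_t\log(e^{2t}m_t/\delta)$. Jensen's inequality for the probability measure $2e^{-2t}dt$ gives
\[
2\int_0^\infty m_t\log(e^{2t}m_t/\delta)\,dt\ge V\log(V/\delta).
\]

For the right side, take coordinates adapted to $\cE\oplus\cF$. Each derivative $\partial_j\Phi_t$ equals $\nabla_\cF P_t^\cF\partial_jh$ multiplied by $1$ or by $e^{-t}$. The same variance formula, applied to $\partial_jh$, yields
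\[
2\int_0^\infty\E\|D\Phi_t\|_{\HS}^2\,dt\le\E|\nabla h|^2.
\]
Gaussian integration by parts gives $|\Phi_t|\le Be^{-t}/\sigma_t$. Finally, $D\Phi_t$ is obtained from $e^{-t}P_t^\cF\nabla^2h$ by multiplying on both sides by contractions, so $\E\|D\Phi_t\|_*\le e^{-t}\E\|\nabla^2h\|_*$. Integrating \eqref{eq:lsi} against $2\,dt$ proves \eqref{eq:var}.
\end{proof}

\subsection{Boundary layers}

Let $b$ be the Lipschitz constant of $f$. Since $f$ is a support function, there is a unit vector $v_0$ with $f(x)\ge b\,(v_0\cdot x)_+$ for all $x$. Taking expectations gives
\begin{equation}\label{eq:b}
b^2\le2\pi M^2.
\end{equation}

We may calculate with $f$ as if it were smooth, in the following sense. The function $f^\kappa(x):=\E f(x+\kappa G)$ is smooth, convex, and $b$-Lipschitz, with bounded Hessian. As $\kappa\downarrow0$, we have $f^\kappa\to f$, and almost everywhere $\nabla f^\kappa\to\nabla f$ and $x\cdot\nabla f=f$. In each argument below, second derivatives of $f^\kappa$ are eliminated by integration by parts or by their sign. The resulting inequality passes to the limit by dominated convergence.

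\begin{lemma}[Lipschitz constant]\label{lem:lip}
If $L>0$, then $b^2\le8M^2/L$.
\end{lemma}

\begin{proof}
A change of measure and Cauchy--Schwarz give $\E\,\partial_{v_0}f(G+sv_0)\le e^{s^2/2}e^{-L/2}M$. Hence, with $r:=\sqrt{L/2}$,
\[
rb\le\E f(G+rv_0)\le M+re^{-L/4}M\le2M.\qedhere
\]
\end{proof}

The next lemma says that a layer of width of order $M/L$ carries as much mass as the tail beyond it.

\begin{lemma}[Mass of a layer]\label{lem:layer}
There are absolute constants $A,L_0\ge1$ with the following property. Let $L\ge L_0$, $\theta:=AM/L$, and $0\le s\le4M$. If
\[
q(s):=\Pp(f\le s)\,\Pp(f\ge s+\theta)\ge e^{-L/4},
\]
then $\Pp(s<f<s+\theta)\ge2q(s)$.
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing $\psi$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Let $h:=\psi((f-s)/\theta)$, and write $\psi',\psi''$ for the derivatives at the same argument. Then
\[
\nabla^2h=\theta^{-2}\psi''\,\nabla f\nabla f^\top+\theta^{-1}\psi'\,\nabla^2f.
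\]
The first matrix has rank at most one. The second is positive semidefinite, so its nuclear norm is its trace. Integration by parts gives
\[
\E[\psi'\Delta f]=\E[\psi'f]-\theta^{-1}\E[\psi''|\nabla f|^2].
\]
Both $\psi'$ and $\psi''$ vanish outside the layer $\{s<f<s+\theta\}$, whose probability we denote by $\ell$. Taking $L_0\ge A$ ensures $\theta\le M$. Lemma~\ref{lem:lip} then yields
\[
\E|\nabla h|^2+\E\|\nabla^2h\|_*\le C\Bigl(\frac{b^2}{\theta^2}+\frac M\theta\Bigr)\ell\le\frac{CL}A\,\ell,
\]
with $C$ independent of $A$.

For a unit vector $v$ and large $L_0$, we have $\E(\partial_vh)^2\le CL^2e^{-L}\le e^{-L/2}$. Writing the variance with an independent copy shows that $\Var h\ge q(s)$. Proposition~\ref{prop:var} with $\cE=\{0\}$ now gives $q(s)L/4\le CL\ell/A$. A large choice of $A$ completes the proof.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:conc}]
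Let $\mu$ be a median of $f(G)$, so that $\mu\le2M$. Gaussian concentration and Lemma~\ref{lem:lip} give
\begin{equation}\label{eq:gauss}
\Pp(|f-\mu|>\varepsilon M)\le2e^{-\varepsilon^2L/16}.
\end{equation}
Suppose that $L\ge L_0$. If $\mu\le s\le4M$, then $\Pp(f\le s)\ge1/2$, and Lemma~\ref{lem:layer} implies
\[
\Pp(f\ge s+\theta)\le\max\bigl\{\tfrac12\Pp(f>s),\ 2e^{-L/4}\bigr\}.
\]
If $0\le s\le\mu-\theta$, it implies in the same way that
\[
\Pp(f\le s)\le\max\bigl\{\tfrac12\Pp(f<s+\theta),\ 2e^{-L/4}\bigr\}.
\]
Iterating from the median, and recalling that $f\ge0$, we obtain
\[
\Pp(|f-\mu|>j\theta)\le2\max\{2^{-j},2e^{-L/4}\}\qquad(j\theta\le2M).
\]
This gives $\Pp(|f-\mu|>\varepsilon M)\le Ce^{-c\varepsilon L}$ for $\varepsilon\le2$. That bound is trivial when $L<L_0$. Together with \eqref{eq:gauss}, it proves \eqref{eq:conc} with $f$ centered at $\mu$. Integrating the tail gives $|M-\mu|\le CM/L$, so we may center at $M$ after changing the constants.
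\end{proof}

\section{Proofs of Theorems~\ref{thm:kkl} and~\ref{thm:junta}}\label{sec:two}

\subsection{Influences, slices, and gradients}

Two lemmas translate small influences into the hypotheses of Proposition~\ref{prop:var}. Both use Pr\'ekopa's theorem~\cite{Pre} that marginals of log-concave functions are log-concave. Let $\varphi$ be the standard normal density. Let $w_v(s)$ be the $(n-1)$-dimensional Gaussian measure of the slice $\{y\in v^\perp:y+sv\in K\}$.

\begin{lemma}[Slices]\label{lem:slice}
For every unit vector $v$ and every $r>0$,
\[
p\le e^{r^2/2}\Inf_v(K)+w_v(r).
\]
In particular, $K$ contains the centered ball of radius $\sqrt{2\log(p/\delta_K)}$.
\end{lemma}

\begin{proof}
The function $w_v$ is even and log-concave. It is therefore a mixture of indicators of intervals $[-a,a]$, $0<a\le\infty$. Such an interval has influence $2a\varphi(a)$, interpreted as $0$ for $a=\infty$, and Gaussian measure at most $\min\{1,2a\varphi(0)\}$. The intervals with $a\le r$ thus contribute at most $e^{r^2/2}\Inf_v(K)$ to $p$. The others have total weight at most $w_v(r)$.

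If $K\subseteq\{x:x\cdot v\le r_0\}$, then $w_v(r)=0$ for $r>r_0$, so $r_0^2\ge2\log(p/\delta_K)$. This proves the last assertion.
\end{proof}

\begin{lemma}[Smoothed gradients]\label{lem:fisher}
Let $\tau>0$ and $u:=P_\tau\ind_K$. For every unit vector $v$,
\[
\E(\partial_vu)^2\le\Inf_v(K)/(2\tau).
\]
\end{lemma}

\begin{proof}
Write $u=e^{-U}$ and $\kappa:=e^{-2\tau}/\sigma_\tau^2\le1/(2\tau)$. By Pr\'ekopa's theorem, $U$ is convex. Differentiating the Gaussian kernel shows that $\kappa I_n-\nabla^2U$ is a positive multiple of a covariance matrix. Hence $0\preceq\nabla^2U\preceq\kappa I_n$. Symmetry of $P_\tau$ gives
\begin{equation}\label{eq:hess}
\E\nabla^2u=\E[(GG^\top-I_n)u]=-e^{-2\tau}A_K.
\end{equation}

Let $d\nu:=u\,d\gamma/p$. This measure is centered, and its potential has Hessian $I_n+\nabla^2U$. The Brascamp--Lieb inequality~\cite{BL} bounds $\Var_\nu g$ by $\E_\nu[\nabla g^\top(I_n+\nabla^2U)^{-1}\nabla g]$. For $g(x)=v\cdot x$, it gives
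\[
1-\frac{e^{-2\tau}\Inf_v(K)}p\le\E_\nu\bigl[v^\top(I_n+\nabla^2U)^{-1}v\bigr]\le1-\frac{\E_\nu\partial_v^2U}{1+\kappa}.
\]
Since $(1+\kappa)e^{-2\tau}=\kappa$, we obtain $\E[u\,\partial_v^2U]\le\kappa\Inf_v(K)$. Also $\partial_v^2u=(\partial_vu)^2/u-u\,\partial_v^2U$ has nonpositive expectation by \eqref{eq:hess}. Thus $\E[(\partial_vu)^2/u]\le\kappa\Inf_v(K)$, and the lemma follows from $u\le1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:kkl}}

Set $\lambda:=\log(V_K/\delta_K)$. If $\lambda$ is below an absolute constant, the claim follows from $\cI\ge\delta_K=e^{-\lambda}V_K$. We may therefore assume that $\lambda$ is large and that $\cI\le V_K\lambda/16$. Define
\[
\tau:=1/\lambda,\qquad u:=P_\tau\ind_K=e^{-U},\qquad h:=u^2.
\]

We first check that smoothing preserves the variance. By Lemma~\ref{lem:slice}, the gauge $f$ of $K$ is $(2\lambda)^{-1/2}$-Lipschitz. The functions $g_\eta:=\min\{1,(1+\eta-f)_+/\eta\}$ converge to $\ind_K$ as $\eta\downarrow0$, and
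\[
\E|\nabla g_\eta|\le\frac{\gamma((1+\eta)K)-\gamma(K)}{\eta\sqrt{2\lambda}}\longrightarrow\frac{\cI}{\sqrt{2\lambda}}.
\]
For bounded Lipschitz $g$, we have $\E|\nabla P_\tau g|\le\E|\nabla g|$ and $\E|P_\tau g-g|\le2\sqrt\tau\,\E|\nabla g|$; see~\cite{Led}. Passing to the limit and using $|\nabla u|\le(2\tau)^{-1/2}$ yields
\[
\E|u-\ind_K|\le2\cI/\lambda,\qquad \E|\nabla u|^2\le\cI/2.
\]
Hence $\E(h-\ind_K)^2\le2\E|u-\ind_K|\le V_K/4$, so $\Var h\ge V_K/4$. Moreover, $\E|\nabla h|^2\le2\cI$.

The Hessian of $h$ is a rank-one matrix minus a positive semidefinite one:
\[
\nabla^2h=4\nabla u\nabla u^\top-2h\nabla^2U.
\]
Consequently, $\|\nabla^2h\|_*\le8|\nabla u|^2-\Delta h$. Since $u$ is even and log-concave, $x\cdot\nabla u\le0$. Integration by parts and \eqref{eq:hess} give
\[
-\E\Delta h=-2\E[u\,G\cdot\nabla u]\le-2\E[G\cdot\nabla u]=-2\E\Delta u\le2\cI.
\]
Thus $\E\|\nabla^2h\|_*\le6\cI$.

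Finally, Lemma~\ref{lem:fisher} gives $\E(\partial_vh)^2\le2\lambda\delta_K$ for every unit vector $v$. Proposition~\ref{prop:var} with $\cE=\{0\}$ and $B=1$ yields
\[
\tfrac14V_K\{\lambda-\log(8\lambda)\}\le56\,\cI.
\]
This proves the theorem for large $\lambda$. \qed

\subsection{Proof of Theorem~\ref{thm:junta}}

The dimension bound follows from $\tr\Lambda\le b^2$ and \eqref{eq:b}. Let $\cF:=\cE^\perp$ and $\theta:=sM$. On $\cE\oplus\cF\oplus\cF$, define
\[
g(y,z,z'):=f(y+z)-f(y+z'),\qquad h:=\theta\psi(g/\theta).
\]
Here $\psi$ is smooth and odd, equals the identity on $[-1,1]$, is constant on $[2,\infty)$, and satisfies $0\le\psi'\le1$. Exchanging $z$ and $z'$ shows that $h$ has conditional mean zero given $y$. Its expected conditional variance is therefore
\[
V=\E h^2\ge\theta^2\,\Pp(|g|>\theta).
\]

The function $f$ can have a large gradient along $\cE$, so its Lipschitz constant is of no use here. We use convexity instead. We have $\E\|\nabla^2f\|_*=\E\Delta f=M$, and hence $\E|\cL f|\le2M$. The function $\tilde h:=2\theta\psi(g/(2\theta))$ is bounded by $4\theta$, so
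\[
\E\bigl[|\nabla g|^2\ind\{|g|\le2\theta\}\bigr]\le\E[\nabla g\cdot\nabla\tilde h]=-\E[\tilde h\,\cL g]\le16\theta M.
\]
The chain rule now gives
\[
\E|\nabla h|^2\le16\theta M,\qquad
\E\|\nabla^2h\|_*\le\frac C\theta\,\E\bigl[|\nabla g|^2\ind\{|g|\le2\theta\}\bigr]+2M\le CM.
\]
For unit vectors $v\in\cF\oplus\cF$, we have $\E(\partial_vh)^2\le2e^{-\lambda}M^2$. Proposition~\ref{prop:var} with $B=2\theta$ therefore yields
\[
V\log\bigl\{e^\lambda V/(2M^2)\bigr\}\le C\theta M.
\]

We may assume that $\Pp(|g|>\theta)\ge1/(s\lambda)$, since otherwise there is nothing to prove. Then $s\ge1/\lambda$ and $V\ge M^2/\lambda^2$. For large $\lambda$, the logarithm is at least $\lambda/2$, so $\Pp(|g|>\theta)\le V/\theta^2\le C/(s\lambda)$. For bounded $\lambda$, Markov's inequality gives $\Pp(|g|>\theta)\le2/s$, which suffices. \qed

\section{Sharpness of the bounds}\label{sec:sharp}

The cube shows that all three theorems are sharp. Let $f(x):=\|x\|_\infty$, with $n$ large. By symmetry, the cube is in $\ell$-position and $\Lambda=I_n/n$, so $L\asymp\log n$. Choose $a$ so that $K:=[-a,a]^n$ has measure $1/2$. Normal tail estimates give
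\[
a^2\asymp\log n,\qquad e^{-a^2/2}\asymp a/n,\qquad M\le a+C/a,\qquad \Pp(f>a+t)\ge ce^{-2at-t^2}\quad(t\ge0).
\]
Hence $\Pp(f>(1+\varepsilon)M)\ge cn^{-C\max\{\varepsilon,\varepsilon^2\}}$, which matches Theorem~\ref{thm:conc} and Corollary~\ref{cor:ell}(i). The dimension in part~(ii) is optimal for random sections of the cube by~\cite{T14}. Also $\cI\asymp na\varphi(a)\asymp\log n$ and $\delta_K=\cI/n$, which matches Theorem~\ref{thm:kkl}.

For the junta theorems, let $\cE$ be any subspace of dimension $d\le\sqrt n$, with projection matrix $\Pi$. This matrix is the cross-covariance of $G$ and $G'$. The normal comparison inequality~\cite[Chapter~4]{LLR} gives
\[
\bigl|\Pp(G\in K,\ G'\in K)-\tfrac14\bigr|\le C\sum_{i,j}|\Pi_{ij}|\exp\Bigl(-\frac{a^2}{1+|\Pi_{ij}|}\Bigr).
\]
Since $\sum_{i,j}\Pi_{ij}^2=d$, the entries with $|\Pi_{ij}|\le1/3$ contribute at most $Cn\sqrt d\,e^{-3a^2/4}$. The remaining entries contribute at most $Cde^{-a^2/2}$. Both quantities tend to zero.

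Thus $\Pp(G\in K\mid\Pi G)\to1/2$ in $L^2$, and every cylinder over $\cE$ differs from $K$ on a set of measure $1/2-o(1)$. The exponent in Corollary~\ref{cor:junta} must therefore be at least linear in $\cI$. Since $\Pp(a<f\le a+t/a)\le Ct$, we also have $\Pp(|f(G)-f(G')|>c/a)\ge1/8$ for small $c$. Relative accuracy $s\asymp1/\log n$ thus requires dimension $e^{c/s}$.

\section{Remaining questions}\label{sec:open}

Our junta theorem for sets has the optimal dependence on the total influence. The following dependence on the accuracy remains open.

\begin{conjecture}[De, Nadimpalli, and Servedio~\cite{DNS}]
In Corollary~\ref{cor:junta}, the dimension can be taken at most $\exp(C\cI/\varepsilon)$.
\end{conjecture}

Our argument loses a factor $1/\varepsilon$ because it controls $f(G)-f(G')$ on the whole space. Only points in a layer of measure $\varepsilon$ around $\partial K$ affect membership in $K$. A version of Theorem~\ref{thm:junta} that retained the probability of this layer, as Lemma~\ref{lem:layer} does, would address the loss. We also do not know whether the bound in Proposition~\ref{prop:one} can be replaced by a power of $\delta$.

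\appendix
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\section{Proof of Proposition~\ref{prop:lsi}}\label{app:lsi}

We differentiate the matrix entropy along the semigroup. The derivative involves the divided difference
\[
\omega(\lambda,\lambda'):=\frac{\log\lambda-\log\lambda'}{\lambda-\lambda'}=\int_0^\infty\frac{ds}{(\lambda+s)(\lambda'+s)}.
\]
It produces the logarithm of a ratio of eigenvalues, which may be arbitrarily large. The following lemma absorbs that logarithm into a nuclear norm.

\begin{lemma}[Matrix estimate]\label{lem:matrix}
Let $\Psi\in C_b^1(\R^n;\R^m)$ satisfy $\E[\Psi\Psi^\top]=\operatorname{diag}(\lambda_1,\dots,\lambda_m)$ with all $\lambda_a>0$. Set $Y^j_{ab}:=\E[\partial_j\Psi_a\,\Psi_b]$. Then
\[
\sum_{j,a,b}\omega(\lambda_a,\lambda_b)(Y^j_{ab})^2\le2\,\E\|D\Psi\|_{\HS}^2+\E\bigl[|\Psi|\,\|D\Psi\|_*\bigr].
\]
\end{lemma}

\begin{proof}
The functions $\phi_a:=\Psi_a/\sqrt{\lambda_a}$ are orthonormal in $L^2(\gamma)$. Define $N^j_{ab}:=\E[\partial_j\phi_a\,\phi_b]$, so that $Y^j_{ab}=\sqrt{\lambda_a\lambda_b}\,N^j_{ab}$. The elementary inequality $\log r/(r-1)\le1+\log_+(1/r)$ gives
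\[
\lambda_b\,\omega(\lambda_a,\lambda_b)\le1+\log_+(\lambda_b/\lambda_a).
\]
The sum in the lemma is therefore at most $S_1+S_2$, where
\[
S_1:=\sum_{j,a,b}\lambda_a(N^j_{ab})^2,\qquad S_2:=\sum_{j,a,b}\lambda_a(N^j_{ab})^2\log_+\frac{\lambda_b}{\lambda_a}.
\]
Bessel's inequality gives $S_1\le\E\|D\Psi\|_{\HS}^2$.

We write $S_2$ as a pairing with the Jacobian. Let $\chi(s):=s_+e^{-s/2}$ and
\[
W_{aj}(x):=\sum_bN^j_{ab}\,\chi\Bigl(\log\frac{\lambda_b}{\lambda_a}\Bigr)\Psi_b(x).
\]
Since $\E[\partial_j\Psi_a\,\Psi_b]=\sqrt{\lambda_a\lambda_b}\,N^j_{ab}$, we have $S_2=\E\langle D\Psi,W\rangle$, where $\langle X,W\rangle:=\sum_{a,j}X_{aj}W_{aj}$. Fourier inversion gives
\[
\chi(s)=\int_\R e^{\mathrm i\tau s}\,\nu(d\tau),\qquad \nu(d\tau):=\frac{d\tau}{2\pi(1/2+\mathrm i\tau)^2},
\]
and the complex measure $\nu$ has total variation $1$. Thus $W=\int W^\tau\nu(d\tau)$, where
\[
W^\tau_{aj}(x):=\lambda_a^{-\mathrm i\tau}\sum_bN^j_{ab}\lambda_b^{\mathrm i\tau}\Psi_b(x).
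\]
It suffices to bound $\E|\langle D\Psi,W^\tau\rangle|$ for each fixed $\tau$.

For $x\in\R^n$, define a complex function of a second Gaussian variable $w$ by
\[
\xi_x(w):=\sum_b\lambda_b^{\mathrm i\tau}\Psi_b(x)\phi_b(w).
\]
Orthonormality gives $\E_w|\xi_x|^2=|\Psi(x)|^2$. For a real unit vector $v$, integration by parts gives
\[
(W^\tau(x)v)_a=\lambda_a^{-\mathrm i\tau}\,\E_w[\partial_v\phi_a\,\xi_x]
=\lambda_a^{-\mathrm i\tau}\,\E_w\bigl[\phi_a\{(v\cdot w)\xi_x-\partial_v\xi_x\}\bigr].
\]
Bessel's inequality and a second integration by parts yield
\begin{equation}\label{eq:ccr}
|W^\tau(x)v|^2\le\E_w|(v\cdot w)\xi_x-\partial_v\xi_x|^2=|\Psi(x)|^2+\E_w|\partial_v\xi_x|^2.
\end{equation}
The first term on the right acts as an operator-norm bound, while the second can be summed over orthogonal directions. Take a singular value decomposition $D\Psi(x)=\sum_ks_ke_kv_k^\top$. By \eqref{eq:ccr} and Cauchy--Schwarz,
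\begin{align*}
|\langle D\Psi(x),W^\tau(x)\rangle|&\le\sum_ks_k|W^\tau(x)v_k|\\
&\le\|D\Psi(x)\|_*\,|\Psi(x)|+\|D\Psi(x)\|_{\HS}\bigl(\E_w|\nabla\xi_x|^2\bigr)^{1/2}.
\end{align*}
The coordinates of $\Psi$ are orthogonal, so averaging over $x$ removes the phases:
\[
\E_x\E_w|\nabla\xi_x|^2=\sum_b\lambda_b\,\E|\nabla\phi_b|^2=\E\|D\Psi\|_{\HS}^2.
\]
Another application of Cauchy--Schwarz gives $S_2\le\E[|\Psi|\,\|D\Psi\|_*]+\E\|D\Psi\|_{\HS}^2$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lsi}]
Fix $\kappa>0$, and define
\[
R_t(x):=P_t(\Phi\Phi^\top)(x)+\kappa I_m,\qquad H(t):=\E\tr(R_t\log R_t).
\]
For $t>0$, the field $R_t$ is smooth, has bounded derivatives, and satisfies $R_t\succeq\kappa I_m$. We may therefore differentiate and integrate by parts:
\[
-H'(t)=\sum_j\E\tr\bigl(\partial_jR_t\;\partial_j\log R_t\bigr).
\]

Fix $x$ and $t$, and set $\Psi(w):=\Phi(e^{-t}x+\sigma_tw)$. Then $R_t(x)=\E[\Psi\Psi^\top]+\kappa I_m$. By continuity, $\Psi$ and its partial derivatives take values in the range of $\E[\Psi\Psi^\top]$. Choose an orthonormal eigenbasis of that range, with eigenvalues $\lambda_a>0$. In the notation of Lemma~\ref{lem:matrix},
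\[
\partial_jR_t(x)=\frac{e^{-t}}{\sigma_t}\bigl\{Y^j+(Y^j)^\top\bigr\},
\]
and this matrix vanishes on the orthogonal complement of the range. The formula for the derivative of the matrix logarithm~\cite[Section~V.3]{Bha} gives
\[
\tr\bigl(\partial_jR_t\;\partial_j\log R_t\bigr)=\sum_{a,b}\omega(\lambda_a+\kappa,\lambda_b+\kappa)(\partial_jR_t)_{ab}^2
\le\frac{4e^{-2t}}{\sigma_t^2}\sum_{a,b}\omega(\lambda_a,\lambda_b)(Y^j_{ab})^2.
\]
Here we used that $\omega$ is symmetric and decreasing in each argument.

Apply Lemma~\ref{lem:matrix}, noting that $D\Psi(w)=\sigma_tD\Phi(e^{-t}x+\sigma_tw)$. Averaging over $x$ gives
\[
-H'(t)\le8e^{-2t}\,\E\|D\Phi\|_{\HS}^2+\frac{4e^{-2t}}{\sigma_t}\,\E\bigl[|\Phi|\,\|D\Phi\|_*\bigr].
\]
The integral of the right side over $t>0$ is the right side of \eqref{eq:lsi}. By bounded convergence, $H(0)-H(\infty)$ tends to the left side of \eqref{eq:lsi} as $\kappa\downarrow0$.
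\end{proof}

\section{Proofs of the corollaries and Proposition~\ref{prop:one}}\label{app:cor}

\begin{proof}[Proof of Corollary~\ref{cor:ell}]
Differentiate $\E f(e^{tT}G)^2$ at $t=0$ for traceless $T$. Minimality shows that $\E[f\,\nabla f\,G^\top]$ is a multiple of the identity, and its trace is $\E f^2$. For a unit vector $v$, integration by parts and $f\,\partial_v^2f\ge0$ give
\[
\E f^2/n=\E[(v\cdot G)f\,\partial_vf]\ge\E(\partial_vf)^2.
\]
The Poincar\'e inequality and \eqref{eq:b} give $\E f^2\le M^2+b^2\le8M^2$. Hence $L\ge\log(n/8)$. Part~(i) follows from Theorem~\ref{thm:conc} for large $n$, and from Gaussian concentration and \eqref{eq:b} for bounded $n$.

For part~(ii), let $H$ be the range of an $n\times k$ standard Gaussian matrix $\Gamma$. Put $\eta:=\varepsilon/20$, and take an $\eta$-net of the unit sphere of $\R^k$ with at most $(3/\eta)^k$ points. By part~(i) and a union bound, $|f(\Gamma x)-M|\le\eta M$ throughout the net, with probability at least $1-Cn^{-c\varepsilon}$.

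Let $S$ be the maximum of $f(\Gamma x)$ on the sphere. Subadditivity gives $S\le(1+\eta)M+\eta S$, and shows that the minimum is at least $(1-\eta)M-\eta S$. Thus $|f(\Gamma x)/M-1|\le\varepsilon/8$ on the whole sphere. The Euclidean ball is in $\ell$-position, so the same conclusion holds for $|\Gamma x|/\E|G|$. Dividing the two estimates proves part~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:junta}]
If $p\le\varepsilon$ or $1-p\le\varepsilon$, take $K'=\emptyset$ or $K'=\R^n$. Assume otherwise, and let $f$ be the gauge of $K$. The S-inequality~\cite{LO} states that $\gamma(tK)\ge\gamma(tP)$ for $t\ge1$, where $P$ is a symmetric slab of measure $p$. The half-width of $P$ is at least $p\sqrt{\pi/2}$. Integrating the tail of $f$ therefore gives $M\le2/p$.

Set $\theta:=\varepsilon/(8\cI)$. The function $s\mapsto\gamma(sK)$ is log-concave by Pr\'ekopa's theorem, so
\[
\gamma((1+\theta)K)\le p\,e^{\theta\cI/p}\le p+\varepsilon/4.
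\]
Theorem~\ref{thm:kkl} and $\cI\ge\delta_K$ imply $\cI\ge cV_K\ge c\varepsilon/2$. We may thus apply Theorem~\ref{thm:junta} with $\lambda:=C\cI/(p\varepsilon^2)\ge1$ and $s:=\theta/M$. For large $C$, it gives
\[
\Pp(G\in K,\ G'\notin K)\le\Pp(1<f\le1+\theta)+\Pp(|f(G)-f(G')|>\theta)\le\varepsilon/2.
\]
Let $q$ be the conditional probability of $K$ given the projection on $\cE$. It is even and log-concave, so $K':=\{q\ge1/2\}$ is a symmetric convex cylinder over $\cE$. Finally,
\[
\gamma(K\triangle K')=\E\min\{q,1-q\}\le2\E[q(1-q)]=2\Pp(G\in K,\ G'\notin K)\le\varepsilon.
\]
The dimension is at most $2\pi e^\lambda$, and $p>\varepsilon$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Set $r:=\frac12\sqrt{\log(1/\delta)}$ and $S:=\sqrt{2\log r}<r$. If $p\le1/r$, take $K'=\emptyset$. Otherwise, Lemma~\ref{lem:slice} gives $w_v(r)\ge p-\delta^{7/8}\ge1/(2r)$.

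Let $g(s)$ be the Gaussian measure of the set of $y\in v^\perp$ such that $y+s'v\in K$ for some $s'\ge s$. This is the slice function of the convex set $K-\R_+v$. It is therefore log-concave and nonincreasing, and $g(r)\ge w_v(r)$. Since $g\le1$, concavity of $\log g$ on $[-S,r]$ gives
\[
g(-S)-g(S)\le\log\frac{g(-S)}{g(S)}\le\frac{2S}{r+S}\log\frac{g(-S)}{g(r)}\le\frac{2S}r\log(2r).
\]

For $y\in v^\perp$, consider the interval $\{s:y+sv\in K\}$. If it meets $[-S,S]$ and omits $S$, then $y$ is counted in $g(-S)-g(S)$. By symmetry, the points $y$ for which it meets $[-S,S]$ and omits $-S$ obey the same bound. For every other $y$, membership of $y+sv$ in $K$ is constant over $|s|\le S$. Hence $K':=(K\cap v^\perp)+\R v$ satisfies
\[
\gamma(K\triangle K')\le\frac{4S}r\log(2r)+\Pp(|v\cdot G|>S)\le\frac{C(\log r)^{3/2}}r.\qedhere
\]
\end{proof}

\end{document}
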